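\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{theoremain}{Main Theorem}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}{\mathrm{op}}

\title{Weak mixing for all smooth time changes of translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an arbitrary translation surface of genus at least two and an arbitrary $C^{1,1}$ time change, we determine the eigenvalues of the time-changed flow in almost every direction. In particular, every such time change is weakly mixing in almost every direction if and only if the surface has no completely periodic direction, and almost every surface has none. For the constant time change we recover the theorem of Arana-Herrera, Chaika and Forni, without using the classification of orbit closures. The proof eliminates the unknown eigenvalue between two integral identities which compare eigenfunctions in different directions.
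\end{abstract}

\tableofcontents

\section{Introduction}

A translation surface $S$ is a closed surface obtained by gluing plane polygons by translations. Every $v\in\R^2$ gives a constant vector field $\partial_v$ away from the finite set $\Sigma$ of cone points. Its flow preserves area, and its return maps are interval exchange transformations. For a positive function $\tau$ on $S$, the \emph{time change} generated by $\tau^{-1}\partial_v$ has the same orbits and preserves $\tau$ times the area. A real number $\omega$ is an \emph{eigenvalue} of this flow when the twisted equation
\begin{equation}\label{eq:eigen}
\partial_v u=i\omega\tau u
\end{equation}
has a nonzero measurable solution. An ergodic flow is \emph{weakly mixing} when $0$ is its only eigenvalue.

On the torus, Kolmogorov \cite{Kol} showed that a smooth time change is conjugate to a linear flow for almost every $v$, so it is not weakly mixing. In higher genus, Avila and Forni \cite{AF}, following Veech \cite{Vee}, proved weak mixing for almost every linear flow. They also treated special flows under regular roof functions whose associated class lies in a set of full measure. Avila and Leguil \cite{AL} allowed any fixed piecewise constant roof coming from a translation surface, over almost every interval exchange. On a \emph{given} surface, the linear flows were treated by Avila and Delecroix \cite{AD} for Veech surfaces and by Arana-Herrera, Chaika and Forni \cite{ACF} in general. The latter work settled a conjecture of Gutkin and rests on the theorems of Eskin, Mirzakhani and Mohammadi. Flows with fixed points are weakly mixing for a different reason, the singularities of the return time; see \cite{KOZ}.

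When the twist is locally constant, equations like \eqref{eq:eigen} are governed by the twisted cocycle of Bufetov and Solomyak \cite{BS} and Forni \cite{ForT}. Rajabzadeh and Safaee \cite{RS} proved that its top Lyapunov exponent is positive for the Haar measure on the torus of twists. The eigenvalue problem for a given time change asks instead about all points of a single line of twists. Moreover, if $\tau$ is not constant, the cohomology class that renormalization attaches to $\tau$ changes with the direction and need not lie in the tautological plane. The arguments above therefore do not apply to a given pair $(S,\tau)$. The purpose of this paper is to solve the problem for every such pair.

Call $\tau$ \emph{admissible} if it is positive on $S$, and $\tau$ and its first derivatives in the flat charts are Lipschitz. Every positive smooth function that is constant near $\Sigma$ is admissible. A covector $\xi\in(\R^2)^*$ defines a closed $1$-form on $S$, but $\tau\xi$ is in general not closed. Each Euclidean structure $w$ on $\R^2$ gives a flat metric on $S$. Let $[\tau\xi]_w\in H^1(S,\R)$ be the class of the orthogonal projection of $\tau\xi$ onto the closed forms in this metric, and put
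\[
\Lambda_\tau=\big\{\xi\in(\R^2)^*:\ [\tau\xi]_w \text{ does not depend on $w$ and belongs to } H^1(S,\Z)\big\}.
\]
This is a discrete subgroup of $(\R^2)^*$. A direction is \emph{completely periodic} if all its leaves are closed or are saddle connections.

\begin{theoremain}
Let $S$ be a translation surface of genus $g\ge2$ and let $\tau$ be admissible. For almost every $v\in\R^2$, the eigenvalues of the flow of $\tau^{-1}\partial_v$ are exactly the numbers
\[
2\pi\xi(v),\qquad \xi\in\Lambda_\tau .
\]
The kernel of every nonzero $\xi\in\Lambda_\tau$ is a completely periodic direction of $S$.
\end{theoremain}

Thus there is a zero-one law: the time change is weakly mixing in almost every direction if $\Lambda_\tau=0$, and in almost no direction otherwise. On a typical surface the first case always occurs, which reverses Kolmogorov's conclusion.

\begin{cor}\label{cor:all}
For a translation surface $S$ of genus $g\ge 2$ the following are equivalent.
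\begin{itemize}
\item[i)] For every admissible $\tau$, the flow of $\tau^{-1}\partial_v$ is weakly mixing for almost every $v$.
\item[ii)] $S$ has no completely periodic direction.
\end{itemize}
Both hold for almost every surface in every stratum.
\end{cor}

On the remaining surfaces, which include all square-tiled ones, the exceptional time changes have infinite codimension (Corollary \ref{cor:codim}). For $\tau\equiv1$ the Main Theorem gives the criterion of \cite{ACF}. Our conclusion is qualitative, and we do not answer the following.

\begin{question}
If $S$ has no completely periodic direction, does every admissible time change have H\"older spectral measures, for Lipschitz observables of zero mean, in almost every direction?
\end{question}

The method has the following sources. The basic identity \eqref{eq:comm} and the use of boundary values of holomorphic functions go back to Forni \cite{For97}; see also Forni and Moll \cite{FM}. Pairing such an identity with the Hilbert transform in the direction variable is a device of integral geometry \cite{PU}. Applying it to merely measurable invariant functions, after smoothing them near the singularities, is to our knowledge the idea behind the recent proofs of ergodicity and weak mixing for irrational triangles \cite{OA1,OA2}. Lemma \ref{lem:geom}(iii) is a form of Veech's criterion, in the spirit of \cite{ForT}. The new ingredient is Proposition \ref{prop:two}. It handles an eigenvalue that depends on the direction in an arbitrary measurable way, together with a twist that is not closed. From Teichm\"uller dynamics we use only Masur's counting bound and the deviation estimate of Athreya and Forni.

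The paper is organized as follows. Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:poincare} shows that $\tau\xi$ is polynomially close to a closed form on the renormalized surfaces, and that a closed form with an almost parallel section is close to an integral one. In Section \ref{sec:two} we suppose that eigenfunctions exist for a set of directions of positive measure. We smooth them, write two identities for each pair of directions, and eliminate the difference of the eigenvalues. The result is that their average over a short interval of directions is almost parallel, with a polynomial error. Section \ref{sec:proof} deduces that a single integral class accounts for the eigenvalues in a set of directions of positive measure. The Luzin--Privalov theorem then extends this relation to the whole Teichm\"uller disc, which proves the Main Theorem. Section \ref{sec:app} contains the applications.

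\section{Preliminaries}\label{sec:prelim}

\subsection{Translation flows and time changes}

We normalize the area $\mu$ of $S$ to be one, and write $S^\circ=S\setminus\Sigma$ and $\bar\tau=\int\tau\,d\mu$. The symbols $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ refer to $L^2(\mu)$, with the inner product linear in the first variable. Put
\[
X=\partial_x,\qquad Y=\partial_y,\qquad X_w=X+wY\quad(w\in\C).
\]
For a real slope $s$, let $\phi^s_\lambda$ be the flow of $X_s$. By scaling, it is enough to prove the first assertion of the Main Theorem for $v=(1,s)$ and almost every $s$.

Let $W^{1,2}$ be the space of $f\in L^2$ with $Xf,Yf\in L^2$. Points have zero capacity, so $C_c^\infty(S^\circ)$ is dense in $W^{1,2}$. Integration by parts therefore gives
\begin{equation}\label{eq:comm}
\ip{X_sf}{Yh}=\ip{Yf}{X_sh},\qquad f,h\in W^{1,2},\ s\in\R .
\end{equation}

If $\phi^s$ is ergodic, an eigenfunction has constant modulus, which we take to be $1$. Almost every orbit avoids $\Sigma$, so \eqref{eq:eigen} may be read either along orbits or in the sense of distributions on $S^\circ$.

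\subsection{The Teichm\"uller disc}

Up to scale, the Euclidean structures on $\R^2$ are parametrized by $w$ in the upper half-plane $\HH$. The Riemann surface $S_w$ has the local coordinate $z_w=y-wx$, and we give it the flat metric of area one. For $w=s+iL^{-2}$ this metric is $L^{-2}dx^2+L^2(dy-s\,dx)^2$, and the $L^2$ norm of a $1$-form $a$ is given by
\begin{equation}\label{eq:norm}
\|a\|_w^2=L^2\|a(X_s)\|^2+L^{-2}\|a(Y)\|^2 .
\end{equation}
The norms $\|\cdot\|_w$ and $\|\cdot\|_{w'}$ are uniformly equivalent when $w$ and $w'$ are at bounded hyperbolic distance.

All forms below are square integrable. \emph{Exact} forms are differentials of functions in $W^{1,2}$, and a form is \emph{closed} if it is closed on $S^\circ$ in the sense of distributions. By Hodge theory, every form is the $w$-orthogonal sum of a closed part and a coexact part $*df$, and closed forms modulo exact forms give $H^1(S)$. We write
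\[
d_w(a)=\inf_{f\in W^{1,2}}\|a-df\|_w .
\]
Then $|\int a\wedge\beta|\le d_w(a)\|\beta\|_w$ for every closed $\beta$. A class in $H^1(S,\Z)$ has a smooth representative $\nu$ with compact support in $S^\circ$, and $\nu=d\vartheta$ for a map $\vartheta:S\to\R/\Z$.

The constant form $dy-s\,dx$ is harmonic for every $w$. Hence
\begin{equation}\label{eq:taut}
\int[\tau\xi]_w\wedge(dy-s\,dx)=\int\tau\xi\wedge(dy-s\,dx)=\bar\tau\,\xi(X_s).
\end{equation}
So the linear map $\xi\mapsto[\tau\xi]_w$ is injective, and $\Lambda_\tau$ is discrete.

\begin{lemma}\label{lem:hol}
There is a basis $\varphi^1_w,\dots,\varphi^g_w$ of the holomorphic forms on $S_w$ which depends holomorphically on $w\in\HH$, as elements of $L^2$. For almost every $s$, the norms $\|\varphi_w^j\|_w$ stay bounded as $w\to s$ nontangentially.
\end{lemma}

\begin{proof}
Fix a symplectic basis $A_j,B_j$ of homology. Consider the map sending a closed complex form $\varphi$ to $\varphi(X_w)\in L^2$ together with its $A$-periods. It is bounded and affine in $w$. It is injective, because a holomorphic form is determined by its $A$-periods. It is surjective, because every $(0,1)$-form is the sum of some $\bar\partial f$ and an antiholomorphic form, and the $A$-periods can then be corrected by a holomorphic form. So its inverse is holomorphic in $w$, and so are the holomorphic forms $\varphi^j_w$ dual to the $A_j$.

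By the bilinear relations, $\|\varphi^j_w\|_w^2$ is a fixed multiple of the imaginary part of the $B_j$-period of $\varphi^j_w$. This period is a holomorphic map $\HH\to\HH$, so it has finite nontangential limits almost everywhere by Fatou's theorem.
\end{proof}

We will use the theorem of Luzin and Privalov \cite[Chapter III]{Koo}: a holomorphic function on $\HH$ with nontangential limit $0$ on a set of positive measure vanishes identically.

\subsection{Generic slopes}

\begin{thm}[Athreya--Forni \cite{AthF}]\label{thm:AF}
For every $S$ there is $\alpha\in(0,1]$ such that the following holds for almost every $s$. For every Lipschitz function $G$ of zero mean there is $K$ with
\[
\Big\|\int_0^TG\circ\phi^s_\lambda\,d\lambda\Big\|_\infty\le KT^{1-\alpha},\qquad T\ge1 .
\]
\end{thm}

For these slopes $\phi^s$ is ergodic. Given $G$ and $T\ge 1$, put
\[
\psi_s=-\int_0^T\Big(1-\frac\lambda T\Big)G\circ\phi^s_\lambda\,d\lambda,\qquad m_s=\frac1T\int_0^TG\circ\phi^s_\lambda\,d\lambda .
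\]
Then
\begin{equation}\label{eq:split}
G=X_s\psi_s+m_s,\qquad \|\psi_s\|_\infty\le T\|G\|_\infty,\qquad\|m_s\|_\infty\le KT^{-\alpha}.
\end{equation}
We fix $\kappa=\alpha/4$ for the rest of the paper.

Masur \cite{Mas} proved that $S$ has $O(R^2)$ saddle connections of length at most $R$. By the Borel--Cantelli lemma, for almost every $s$ there is $c>0$ such that every saddle connection, with holonomy $(x,y)$, satisfies $|y-sx|\ge c\max(1,|x|)^{-1-\kappa/10}$. Separating the cases $|x|\le L$ and $|x|>L$, we find that for $L\ge1$ every saddle connection of $S_{s+iL^{-2}}$ has length at least
\begin{equation}\label{eq:sys}
\sigma=cL^{-\kappa/10},
\end{equation}
where we may assume $c\le1$. We call $s$ \emph{generic} if it satisfies this bound and the conclusion of Theorem \ref{thm:AF}.

\section{Twisted Poincar\'e inequalities}\label{sec:poincare}

\begin{lemma}\label{lem:geom}
Suppose that all saddle connections of $S_w$ have length at least $\sigma$, where $0<\sigma\le1$. There is $C$, depending only on $g$, with the following properties.
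\begin{itemize}
\item[(i)] For $f\in W^{1,2}$ we have $\|f-\int f\|\le C\sigma^{-2}\|df\|_w$.
\item[(ii)] A closed form $\beta$ with integer periods and $\|\beta\|_w<\sigma^2/C$ is exact.
\item[(iii)] Let $\beta$ be real and closed. Let $f\in W^{1,2}$ satisfy $|f|\le1$, $\int|f|\ge\frac12$ and
\[
\|df-if\beta\|_w\le\epsilon\le\sigma^2/C .
\]
Then there is a real closed form $\beta'$ with periods in $2\pi\Z$ such that $\|\beta-\beta'\|_w\le C\epsilon/\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Every homotopically nontrivial loop has length at least $\sigma$. So a ball of radius at most $\sigma/10$ is isometric to a ball in a flat cone of angle between $2\pi$ and $2\pi(2g-1)$. Such a ball $B$ is convex and simply connected, and its area is comparable to the square of its radius. It satisfies the Poincar\'e inequality with a uniform constant: the root mean square deviation of $f$ from its mean on $B$ is at most $C\|df\|_{L^2(B)}$.

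Put $\rho=\sigma/100$ and choose a maximal $\rho$-separated set $\{x_k\}$. It has at most $C\sigma^{-2}$ points. Let $B_k$ and $B_k^*$ be the balls about $x_k$ of radii $2\rho$ and $6\rho$. They have bounded overlap, and there is a partition of unity $\chi_k$ subordinate to $\{B_k\}$ with $|d\chi_k|\le C/\sigma$. Call $k$ and $l$ \emph{neighbours} if $B_k$ meets $B_l$. In that case $B_l\subset B_k^*$, so the means of $f$ on $B_k$ and $B_l$ differ by at most $C\|df\|_w$. Following a chain of neighbours, any two of these means differ by at most $C\sigma^{-2}\|df\|_w$. This gives (i).

For a closed form $\beta$, choose primitives $b_k$ on the balls $B_k^*$. For neighbours, $c_{kl}=b_k-b_l$ is a constant, and $(c_{kl})$ is a \v Cech cocycle representing $[\beta]$. If each $b_k$ has mean zero on $B_k$, then $|c_{kl}|\le C\|\beta\|_w$. The periods of $\beta$ are generated by the sums of the $c_{kl}$ along simple cycles of neighbours. Each such sum is at most $C\sigma^{-2}\|\beta\|_w$ in absolute value, and (ii) follows.

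In (iii), we have $\|d|f|\|_w\le\epsilon$. By the chain estimate, $|f|$ has mean at least $1/3$ on every $B_k$. The differential of $e^{-ib_k}f$ is $e^{-ib_k}(df-if\beta)$. So on $B_k^*$ the function $e^{-ib_k}f$ is within $C\epsilon$, in mean, of a constant $a_k$ with $|a_k|\ge1/4$. We add a constant to $b_k$ to make $a_k$ positive. Comparing on $B_l$, we get $|a_ke^{ic_{kl}}-a_l|\le C\epsilon$. Therefore
\[
c_{kl}=2\pi n_{kl}+e_{kl},\qquad n_{kl}\in\Z,\quad |e_{kl}|\le C\epsilon .
\]
Since $\epsilon$ is small, $(n_{kl})$ and $(e_{kl})$ are both cocycles. The forms $\sum_le_{kl}\,d\chi_l$ on the balls $B_k$ glue to a closed form of norm at most $C\epsilon/\sigma$, representing the class of $(e_{kl})$. Subtracting it from $\beta$ gives $\beta'$.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $s$ be generic and $\xi\in(\R^2)^*$. For $L\ge1$ and $w=s+iL^{-2}$, the coexact part $\gamma$ of $\tau\xi$ satisfies $\|\gamma\|_w\le CL^{-\kappa}$, with $C$ independent of $L$.
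\end{lemma}

\begin{proof}
Write $d\tau\wedge\xi=G\,dx\wedge dy$. The function $G$ is Lipschitz and has zero mean. Let $\gamma=*df$ with $\int f=0$. By \eqref{eq:split}, \eqref{eq:norm} and Lemma \ref{lem:geom}(i),
\[
\|df\|_w^2=\Big|\int\tau\xi\wedge df\Big|=\Big|\int Gf\Big|\le CT\|X_sf\|+KT^{-\alpha}\|f\|\le C\big(TL^{-1}+T^{-\alpha}\sigma^{-2}\big)\|df\|_w .
\]
Take $T=L^{1/2}$ and use \eqref{eq:sys}.
\end{proof}

\section{Comparing eigenfunctions in two directions}\label{sec:two}

Put $F=Y\tau$. Let $\eta\in(0,1/4)$ be a small constant depending only on $\tau$, which is fixed in the proof of Proposition \ref{prop:two}.

\begin{definition}\label{def:good}
A \emph{good family} is a compact set $E$ of generic slopes together with a continuous map $s\mapsto(\omega_s,u_s)\in\R\times L^2$ on $E$, such that
\begin{itemize}
\item[i)] $|u_s|=1$ and $D_su_s=0$, where $D_s=X_s-i\omega_s\tau$;
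\item[ii)] the constant $K$ of Theorem \ref{thm:AF} for $G=F$ is the same for all $s\in E$;
\item[iii)] all the $u_s$ lie within distance $\eta$ of one of them, denoted by $u_*$.
\end{itemize}
\end{definition}

We fix a good family for this section. Constants $C$ may depend on the family. Constants $C_0$ depend only on $\tau$, and in particular not on $\eta$.

\subsection{Smoothing the eigenfunctions}

\begin{lemma}\label{lem:smooth}
For every $\epsilon>0$ there are $N\ge1$ and a measurable family $f_s\in W^{1,2}$, $s\in E$, with $|f_s|\le1$ and
\[
\|f_s-u_s\|<\epsilon,\qquad\|D_sf_s\|<\epsilon/N,\qquad\|Yf_s\|<\epsilon N .
\]
\end{lemma}

\begin{proof}
Let $r$ be small and $N$ large. Put $w=s+iN^{-2}$, and let $\rho$ be the distance to $\Sigma$ in $S_w$. Each point is joined to a nearest cone point by a straight segment. Hence $\mu\{\rho\le r'\}\le Cr'^2$ for all $r'>0$, with $C$ depending only on the cone angles. Define
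\[
\chi=\min\Big(1,\frac{\log_+(\rho/r^2)}{\log(1/r)}\Big).
\]
This function vanishes where $\rho\le r^2$ and equals $1$ where $\rho\ge r$. Summing over dyadic ranges of $\rho$, we obtain
\[
N^2\|X_s\chi\|^2+N^{-2}\|Y\chi\|^2\le\frac1{\log^2(1/r)}\int_{r^2<\rho<r}\rho^{-2}\,d\mu\le\frac C{\log(1/r)} .
\]

Let $V_y$ denote composition with the flow of $Y$ at time $y$. Put $\ell=r^2/(2N)$ and $\tilde u=\ell^{-1}\int_0^\ell V_yu_s\,dy$, so that $Y\tilde u=(V_\ell u_s-u_s)/\ell$. The set $\{u_s\}$ is compact in $L^2$. So for fixed $r$, as $N\to\infty$, we have $\|\tilde u-u_s\|\to0$ and $\|Y\tilde u\|=o(N)$, uniformly in $s$.

On the open set $\{\rho>r^2/2\}$, the vertical translations by $y\in[0,\ell]$ are defined and commute with $X_s$. There
\[
D_s\tilde u=\frac{i\omega_s}\ell\int_0^\ell(V_y\tau-\tau)V_yu_s\,dy,\qquad\text{so}\qquad|D_s\tilde u|\le Cr^2/N .
\]
It follows that $f_s=\chi\tilde u$ satisfies the three inequalities, if we first choose $r$ small and then $N$ large. For a fixed function, these inequalities are open conditions on $s$. By compactness we may therefore take $s\mapsto f_s$ measurable with finitely many values.
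\end{proof}

\subsection{Kernels}

Let $J\subset\R$ be a bounded measurable set. For a bounded measurable map $s\mapsto A_s$ from $J$ to a separable Hilbert space, put
\[
|A|_\infty=\sup_s\|A_s\|,\qquad[A]=\sup\Big\{\Big\|\int_J\theta(s)A_s\,ds\Big\|:\ \|\theta\|_{L^2(J)}\le1\Big\}.
\]
For a bounded kernel $k(s,t)$, let $\|k\|_\op$ be its operator norm on $L^2(J)$.

\begin{lemma}\label{lem:kernels}
\begin{itemize}
\item[(i)] $[A]\le|J|^{1/2}|A|_\infty$, and both $[A\otimes B]$ and $[B\otimes A]$ are at most $[A]\,|B|_\infty$.
\item[(ii)] $\|\ip{A_s}{B_t}\|_\op\le[A][B]$, with equality when $A=B$.
\item[(iii)] If $k$ is bounded and $(t-s)k(s,t)$ is a finite sum $\sum_j\ip{A^j_s}{B^j_t}$, then
\[
\|k\|_\op\le\pi\sum_j|A^j|_\infty|B^j|_\infty .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The first inequality in (i) is Cauchy--Schwarz. For the second, expand $B_s$ in an orthonormal basis, with coordinates $B_s^n$. Then
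\[
\Big\|\int\theta A\otimes B\Big\|^2=\sum_n\Big\|\int\theta B^nA\Big\|^2\le[A]^2\int|\theta(s)|^2\|B_s\|^2\,ds .
\]
Part (ii) follows from the definitions.

For (iii), convolution with $t/(t^2+\lambda^2)$ has norm at most $\pi$ on square integrable functions with values in a Hilbert space, by Plancherel's theorem. So the kernel $k(s,t)(t-s)^2/((t-s)^2+\lambda^2)$ obeys the stated bound. Let $\lambda\to0$ and use dominated convergence.
\end{proof}

\subsection{Eliminating the eigenvalue}

\begin{prop}\label{prop:two}
Let $I$ be an interval with $|I|\le1$ and put $J=E\cap I$. Let $f_s$ be given by Lemma \ref{lem:smooth} with $\epsilon\le\min(\eta,|I|^{1/2})$, and put $W_s=Yf_s$. Then, on $J$,
\[
[W]\le C|I|^{\kappa/2},
\]
with $C$ independent of $I$, $\epsilon$ and $N$.
\end{prop}

\begin{proof}
Put $g_s=D_sf_s$ and $\Theta=[W]$, which is finite. Let $T=|I|^{-1/4}$, and write $F=X_t\psi_t+m_t$ as in \eqref{eq:split}. Put
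\[
Z_t=W_t-i\omega_t\psi_tf_t,\qquad b=T|I|^{1/2}.
\]
By Lemma \ref{lem:kernels}(i), we have $[Z-W]\le Cb$.

\medskip
\emph{Step 1: two identities.} Let $s,t\in J$ and $\delta=\omega_s-\omega_t$. Then
\begin{equation}\label{eq:Dt}
D_tf_s=g_s+(t-s)W_s+i\delta\tau f_s .
\end{equation}
The operator $D_t$ is skew-symmetric, so $\ip{D_tf_s}{f_t}=-\ip{f_s}{g_t}$. Substituting \eqref{eq:Dt}, we get
\begin{equation}\label{eq:one}
(t-s)\ip{W_s}{f_t}+i\delta\ip{\tau f_s}{f_t}=R_1,\qquad R_1=-\ip{f_s}{g_t}-\ip{g_s}{f_t}.
\end{equation}
Next, \eqref{eq:comm} gives
\[
\ip{D_tf_s}{W_t}-\ip{W_s}{g_t}=-i\omega_t\int\tau\,Y(f_s\overline{f_t})=i\omega_t\ip{f_s}{Ff_t}.
\]
Differentiating along the orbits of $\phi^t$, we have $D_t(\psi_tf_t)=(F-m_t)f_t+\psi_tg_t$. Hence
\[
\ip{D_tf_s}{\psi_tf_t}=-\ip{f_s}{(F-m_t)f_t+\psi_tg_t}.
\]
The terms containing $F$ cancel in $\ip{D_tf_s}{Z_t}$. Substituting \eqref{eq:Dt} again, we get
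\begin{equation}\label{eq:two}
(t-s)\ip{W_s}{Z_t}+i\delta\ip{\tau f_s}{Z_t}=R_2,
\end{equation}
where
\[
R_2=\ip{W_s}{g_t}-\ip{g_s}{Z_t}+i\omega_t\ip{f_s}{m_tf_t-\psi_tg_t}.
\]

\medskip
\emph{Step 2: elimination of $\delta$.} Define
\[
k_1=\ip{W_s}{Z_t}\ip{\tau f_s}{f_t},\qquad k_2=\ip{W_s}{f_t}\ip{\tau f_s}{Z_t}.
\]
From \eqref{eq:one} and \eqref{eq:two},
\[
(t-s)(k_1-k_2)=R_2\ip{\tau f_s}{f_t}-R_1\ip{\tau f_s}{Z_t}.
\]
A product of two inner products is an inner product of tensors. So the right side has the form required in Lemma \ref{lem:kernels}(iii). We have
\[
|f|_\infty\le1,\qquad|g|_\infty\le\epsilon/N,\qquad|W|_\infty\le\epsilon N,\qquad|Z|_\infty\le\epsilon N+CT .
\]
Each term contains either $m_t$ and no factor $W$ or $Z$, or one factor $g$ and at most one factor among $W$, $Z$ and $\psi$. Since $\epsilon\le T^{-2}$, it follows that
\begin{equation}\label{eq:k}
\|k_1-k_2\|_\op\le C(\epsilon^2+\epsilon T+T^{-\alpha})\le CT^{-\alpha}.
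\end{equation}

\medskip
\emph{Step 3: absorption.} Choose $p,q\in C_c^\infty(S^\circ)$, depending only on the family, with $\|p-u_*\|\le\eta$ and $\|q-\tau u_*\|\le\eta$. Put $p_t=f_t-p$ and $q_s=\tau f_s-q$. Their norms are at most $C_0\eta$. Since $\ip{\tau u_*}{u_*}=\bar\tau$, we also have
\begin{equation}\label{eq:mean}
|\ip qp-\bar\tau|\le C_0\eta,\qquad|\ip{\tau f_s}{f_t}-\bar\tau|\le C_0\eta .
\end{equation}
We expand
\[
k_1-\ip qp\ip{W_s}{W_t}=\ip{W_s\otimes q_s}{Z_t\otimes f_t}+\ip{W_s\otimes q}{Z_t\otimes p_t}+\ip qp\ip{W_s}{Z_t-W_t}.
\]
By Lemma \ref{lem:kernels}, the operator norm of this kernel is at most $C_0\eta\Theta^2+Cb\Theta$. Similarly,
\[
k_2=\ip{W_s}p\ip{\tau f_s}{Z_t}+\ip{W_s}{p_t}\ip q{Z_t}+\ip{W_s\otimes q_s}{p_t\otimes Z_t}.
\]
Integrating by parts against the smooth functions $p$ and $q$, we get $|\ip{W_s}p|\le C$ and $|\ip q{Z_t}|\le CT$. So the three terms have operator norms at most
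\[
C|I|^{1/2}(\Theta+Cb),\qquad Cb\Theta,\qquad C_0\eta\Theta(\Theta+Cb),
\]
respectively. The kernel $\ip{W_s}{W_t}$ has norm exactly $\Theta^2$. Combining these bounds with \eqref{eq:k} and \eqref{eq:mean}, we obtain
\[
\bar\tau\Theta^2\le C_0\eta\Theta^2+C(b\Theta+b^2+T^{-\alpha}).
\]
We now fix $\eta$ so that $C_0\eta\le\bar\tau/2$, both here and in \eqref{eq:mean}. Then
\[
\Theta\le C(b+T^{-\alpha/2})\le C|I|^{\alpha/8}=C|I|^{\kappa/2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:section}
Let $t\in E$ be a density point of $E$. For all large $L$ there is $f\in W^{1,2}$ with $|f|\le1$, $\int|f|\ge\frac12$ and
\[
\|df-i\omega_t\tau f\,dx\|_w\le CL^{-\kappa},\qquad w=t+iL^{-2}.
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:two} with $I=[t-L^{-2},t+L^{-2}]$ and $\epsilon=L^{-2}$. For large $L$ we have $|J|\ge L^{-2}$, and $\Theta=[W]\le CL^{-\kappa}$. Let $f$ be the average of $f_s$ over $s\in J$. Then $|f|\le1$ and $\|f-u_*\|\le2\eta$, so $\int|f|\ge\frac12$. Moreover,
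\[
\|Yf\|\le\Theta|J|^{-1/2}\le\Theta L .
\]

To estimate $D_tf$, we average \eqref{eq:Dt} over $s\in J$. The first term contributes at most $\epsilon$. The second contributes at most $L^{-2}\Theta|J|^{-1/2}\le\Theta/L$. For the third, \eqref{eq:one} and \eqref{eq:mean} give
\[
|\omega_s-\omega_t|\le CL^{-2}|\ip{W_s}{f_t}|+C\epsilon .
\]
By the definition of $\Theta$, we have $\int_J|\ip{W_s}{f_t}|^2ds\le\Theta^2$. So the average of $|\omega_s-\omega_t|$ is at most $C\Theta/L+C\epsilon$.

Altogether $\|D_tf\|\le CL^{-1-\kappa}$. By \eqref{eq:norm}, the square of the norm in the statement is $L^2\|D_tf\|^2+L^{-2}\|Yf\|^2$, which proves the claim.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We first attach an integral class to the eigenvalues of a good family.

\begin{prop}\label{prop:integer}
Let $t\in E$ be a density point of a good family. There is a closed form $\nu$ with integer periods such that $d_w(\omega_t\tau\,dx-2\pi\nu)\to0$ as $w\to t$ nontangentially.
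\end{prop}

\begin{proof}
Let $L=2^j$ be large and put $w_j=t+iL^{-2}$. Let $\beta_j$ be the closed part of $\omega_t\tau\,dx$ on $S_{w_j}$, and let $f$ be given by Proposition \ref{prop:section}. Since $|f|\le1$, Lemma \ref{lem:closed} gives $\|df-if\beta_j\|_{w_j}\le CL^{-\kappa}$. By \eqref{eq:sys}, Lemma \ref{lem:geom}(iii) applies. It yields a closed form $\beta_j'$ with periods in $2\pi\Z$ such that
\[
\|\omega_t\tau\,dx-\beta_j'\|_{w_j}\le CL^{-9\kappa/10}.
\]
The norms at $w_j$ and $w_{j+1}$ differ by a factor of at most $2$. So $\|\beta'_j-\beta'_{j+1}\|_{w_j}\le CL^{-9\kappa/10}$, which is $o(\sigma^2)$. By Lemma \ref{lem:geom}(ii), the class of $\beta_j'$ is eventually constant. Let $2\pi\nu$ represent it. Then the asserted convergence holds along the sequence $w_j$. A point tending nontangentially to $t$ stays at bounded hyperbolic distance from this sequence, so it holds nontangentially as well.
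\end{proof}

\begin{proof}[Proof of Main Theorem]
\emph{There are no other eigenvalues.} Consider the triples $(s,\omega,u)$ with $|u|=1$ and $X_su=i\omega\tau u$, such that $\omega$ is not of the form $2\pi\xi(X_s)$ with $\xi\in\Lambda_\tau$. They form a Borel subset of $\R\times\R\times L^2$. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, its projection to the first factor is Lebesgue measurable and carries a measurable section.

Suppose that this projection has positive measure. By Lusin's theorem and the separability of $L^2$, the section restricts to a good family with $|E|>0$. There are countably many integral classes. So one form $\nu$ satisfies Proposition \ref{prop:integer} for all $t$ in a set $E'\subset E$ of positive measure. Define $\xi\in(\R^2)^*$ by
\begin{equation}\label{eq:xi}
\bar\tau\,\xi(X_s)=\int\nu\wedge(dy-s\,dx),\qquad s\in\R .
\end{equation}

Let $t\in E'$ and $w=t+iL^{-2}$. The closed form $dy-t\,dx$ has norm $L^{-1}$ on $S_w$. Pairing it with $\omega_t\tau\,dx-2\pi\nu$ and letting $L\to\infty$, we get
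\[
\omega_t=2\pi\xi(X_t).
\]
The form $\tau\xi-\xi(X_t)\tau\,dx=\xi(Y)\tau(dy-t\,dx)$ has norm $O(L^{-1})$ on $S_w$. Therefore the form $a=\tau\xi-\nu$, which does not depend on $t$, satisfies $d_w(a)\to0$ as $w\to t$ nontangentially, for every $t\in E'$.

With the basis of Lemma \ref{lem:hol}, the functions $w\mapsto\int a\wedge\varphi_w^j$ are holomorphic on $\HH$. They are bounded in modulus by $d_w(a)\|\varphi^j_w\|_w$. So they have nontangential limit $0$ at almost every point of $E'$, and they vanish identically by the Luzin--Privalov theorem. Since $a$ is real, it is orthogonal to all harmonic forms on every $S_w$. This means that $[\tau\xi]_w=[\nu]$ for all $w$. Thus $\xi\in\Lambda_\tau$, and the equality $\omega_t=2\pi\xi(X_t)$ contradicts the choice of the family.

\medskip
\emph{Every $\xi\in\Lambda_\tau$ gives an eigenvalue.} Let $\nu=d\vartheta$ represent $[\tau\xi]_w$, and let $s$ be generic. For $L=2^j$ and $w_j=s+iL^{-2}$, the closed part of $a=\tau\xi-\nu$ is exact. Write it as $dh_j$ with $\int h_j=0$. By Lemma \ref{lem:closed}, $\|a-dh_j\|_{w_j}\le CL^{-\kappa}$. Lemma \ref{lem:geom}(i) and \eqref{eq:sys} then give
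\[
\|h_{j+1}-h_j\|\le C\sigma^{-2}L^{-\kappa}\le CL^{-4\kappa/5}.
\]
So $h_j$ converges in $L^2$ to a real function $h$. By \eqref{eq:norm}, $X_sh_j\to a(X_s)$ in $L^2$. Hence $X_sh=\xi(X_s)\tau-X_s\vartheta$, and $e^{2\pi i(h+\vartheta)}$ is an eigenfunction with eigenvalue $2\pi\xi(X_s)$.

\medskip
\emph{The kernel is completely periodic.} Let $\xi\in\Lambda_\tau$ be nonzero. The definition of $\Lambda_\tau$ does not depend on coordinates, so we may assume $\xi=c\,dx$ with $c>0$. Let $\beta_R$ be the closed part of $\tau\xi$ for $w=iR$. All the $\beta_R$ lie in the same integral class. They are orthogonal projections for the norm $(\|a(X)\|^2+R^2\|a(Y)\|^2)^{1/2}$, so
\[
\|\beta_R(X)\|^2+R^2\|\beta_R(Y)\|^2\le c^2\|\tau\|^2 .
\]
As $R\to\infty$, a subsequence converges weakly to a closed form $h\,dx$ with integer periods. Closedness says that $h$ is invariant under the vertical flow.

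If $h'\in L^2$ is any real function invariant under the vertical flow, then $h'dx$ is closed, and so $\int(c\tau-\beta_R(X))h'=0$. Hence $h$ is the conditional expectation of $c\tau$ with respect to the invariant sets of the vertical flow. In particular,
\[
0<c\min\tau\le h\le c\max\tau .
\]
So $h\,dx=d\vartheta$ for a Lipschitz map $\vartheta:S\to\R/\Z$. This map is constant on vertical leaves, and increases at speed at least $c\min\tau$ along horizontal segments. A vertical leaf therefore meets each compact horizontal segment in finitely many points. By compactness of $S$, every vertical leaf is closed or is a saddle connection.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Surfaces on which every time change is weakly mixing}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Suppose that $S$ has no completely periodic direction. By the Main Theorem, $\Lambda_\tau=0$ for every admissible $\tau$, so for almost every $v$ the only eigenvalue is $0$. The flow is ergodic for almost every $v$, hence weakly mixing.

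Conversely, suppose that the vertical direction is completely periodic. Then $S$ is a union of vertical cylinders. On each cylinder choose a smooth positive function $\tau$ of $x$, equal to $1$ near the boundary, such that the integral of $\tau\,dx$ across the cylinder is an integer. This defines an admissible $\tau$. We have $\tau\,dx=d\vartheta$, where $\vartheta:S\to\R/\Z$ vanishes on the boundaries of the cylinders. So $e^{2\pi i\vartheta}$ is an eigenfunction with nonzero eigenvalue for every non-vertical $v$.

In this situation $[dx]$ is a real linear combination of the classes dual to the core curves. These curves are disjoint, so they span a rational subspace of dimension at most $g$. Hence $[dx]$ vanishes on a rational subspace of $H_1(S,\R)$ of dimension at least $g\ge2$. Thus a surface with a completely periodic direction carries two independent integral cycles with parallel holonomy vectors. For each of the countably many pairs of cycles, this is a nontrivial quadratic equation in period coordinates. So almost every surface has no completely periodic direction.
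\end{proof}

\begin{rmk}
The exceptional set of directions must depend on $\tau$. Given $v\ne0$, choose $\xi$ with $\xi(v)=1$. For each $n\ge1$ there is a smooth closed form $\beta_n$ with compact support in $S^\circ$, bounded independently of $n$, such that $n\xi+\beta_n$ has integer periods. For large $n$ the function $\tau=1+\beta_n(v)/n$ is admissible, and $2\pi n$ is an eigenvalue of the flow of $\tau^{-1}\partial_v$.
\end{rmk}

\subsection{The exceptional time changes}

\begin{cor}\label{cor:codim}
Let $S$ be any translation surface of genus $g\ge2$. The admissible $\tau$ that fail to be weakly mixing in almost every direction lie in a countable union of closed linear subspaces of infinite codimension in $C^{1,1}$.
\end{cor}

\begin{proof}
Let $0\ne\xi\in\Lambda_\tau$, and let $\nu$ represent $[\tau\xi]_w$. By \eqref{eq:taut}, the nonzero covector $\xi_\nu=\bar\tau\xi$ depends only on $[\nu]$. For every $w$ and every holomorphic form $\varphi=h\,dz_w$ on $S_w$, we have $\int\tau\xi\wedge\varphi=\int\nu\wedge\varphi$. That is,
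\begin{equation}\label{eq:linear}
\xi_\nu(X_w)\int\tau h\,d\mu=\Big(\int\nu\wedge\varphi\Big)\int\tau\,d\mu .
\end{equation}
For fixed $[\nu]$ these are continuous linear conditions on $\tau$. Note that $\xi_\nu(X_w)\neq0$, since $\xi_\nu$ is real and $w$ is not.

Fix a cone point of order $m\ge1$. For each $w$, choose $\varphi$ not vanishing there. Near the cone point, the corresponding $h$ is asymptotic to a nonzero multiple of $(y-wx)^{-m/(m+1)}$. These homogeneous functions are linearly independent for distinct $w$, because their continuations in the variable $y/x$ have distinct singular points. So the functions $h$ are linearly independent modulo constants, and \eqref{eq:linear} imposes infinitely many independent conditions.
\end{proof}

For example, no linear flow on a square-tiled surface is weakly mixing. In genus at least two, it becomes weakly mixing in almost every direction after any admissible time change outside these subspaces.

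\subsection{Linear flows}

For $\tau\equiv1$ the form $\tau\xi$ is closed, so $\Lambda_\tau$ consists of the constant forms with integer periods. The Main Theorem then contains the following result.

\begin{cor}[Arana-Herrera--Chaika--Forni \cite{ACF}]
The linear flow on a translation surface of genus $g\ge2$ is weakly mixing in almost every direction if and only if the plane spanned by $[dx]$ and $[dy]$ in $H^1(S,\R)$ contains no nonzero integral class.
\end{cor}

When this plane does contain integral classes, the Main Theorem also shows that they account for all the eigenvalues, in almost every direction.

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{ForT22}

\bibitem[ACF24]{ACF} F. Arana-Herrera, J. Chaika and G. Forni, \emph{Weak mixing in rational billiards}, arXiv:2410.11117.

\bibitem[AthF08]{AthF} J. Athreya and G. Forni, \emph{Deviation of ergodic averages for rational polygonal billiards}, Duke Math. J. 144 (2008), 285--319.

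\bibitem[AD16]{AD} A. Avila and V. Delecroix, \emph{Weak mixing directions in non-arithmetic Veech surfaces}, J. Amer. Math. Soc. 29 (2016), 1167--1208.

\bibitem[AF07]{AF} A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007), 637--664.

\bibitem[AL16]{AL} A. Avila and M. Leguil, \emph{Weak mixing properties of interval exchange transformations and translation flows}, arXiv:1605.03048.

\bibitem[BS20]{BS} A. Bufetov and B. Solomyak, \emph{A spectral cocycle for substitution systems and translation flows}, J. Anal. Math. 141 (2020), 165--205.

\bibitem[For97]{For97} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997), 295--344.

\bibitem[For22]{ForT} G. Forni, \emph{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. 24 (2022), 4225--4276.

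\bibitem[FM25]{FM} G. Forni and N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, arXiv:2510.18128.

\bibitem[KOZ26]{KOZ} A. Kanigowski, A. Okunev and R. Zelada, \emph{Weak mixing for area preserving flows on surfaces}, arXiv:2602.15719.

\bibitem[Kec95]{Kec} A. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem[Kol53]{Kol} A. N. Kolmogorov, \emph{On dynamical systems with an integral invariant on the torus}, Dokl. Akad. Nauk SSSR 93 (1953), 763--766.

\bibitem[Koo98]{Koo} P. Koosis, \emph{Introduction to $H_p$ Spaces}, second edition, Cambridge University Press, 1998.

\bibitem[Mas90]{Mas} H. Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems 10 (1990), 151--176.

\bibitem[OA26a]{OA1} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint, September 2026, github.com/openai/math.

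\bibitem[OA26b]{OA2} OpenAI, \emph{Weak mixing of triangular billiards with an irrational angle}, preprint, October 2026, github.com/openai/math.

\bibitem[PU05]{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005), 1093--1110.

\bibitem[RS23]{RS} H. Rajabzadeh and P. Safaee, \emph{Nondegeneracy of the spectrum of the twisted cocycle for interval exchange transformations}, arXiv:2309.05175.

\bibitem[Vee84]{Vee} W. Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984), 1331--1359.

\end{thebibliography}

\end{document}
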